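\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\C}{\mathcal C}
\newcommand{\Lv}{\mathcal L}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Polynomial convexity at parabolic points]{On Local Polynomial Convexity at Parabolic Complex Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a smooth real $n$-manifold in $\CC^n$ is locally polynomially convex at a nondegenerate complex point if and only if it satisfies a sign condition of Nirenberg--Treves type. This decides the parabolic case in every dimension, with no assumption on the set of complex points. When the condition fails at a parabolic point, we show that the local hull is filled by holomorphic discs, and we determine its thickness.
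\end{abstract}
\maketitle

\section{Introduction}
Let $M\subset\CC^n$, $n\ge2$, be a real $n$-dimensional submanifold of class $\C^\infty$. It is \emph{locally polynomially convex} at $p$ if some compact neighborhood of $p$ in $M$ is polynomially convex. This always holds at totally real points. A nondegenerate complex point has a Bishop invariant $\gamma\in[0,\infty]$, and is elliptic, parabolic or hyperbolic according as $\gamma<\frac12$, $\gamma=\frac12$ or $\gamma>\frac12$.

Bishop \cite{Bis} showed that local polynomial convexity fails at elliptic points, and the hull there was described by Kenig and Webster \cite{KW} and by Huang \cite{Hua}. Forstneri\v c and Stout \cite{FS} proved that it holds at hyperbolic points of surfaces. Alagandala \cite{Ala} extended this to $n\ge3$ under additional hypotheses on the normal form.

At a parabolic point the quadratic terms do not decide the matter. Isolated parabolic points of surfaces were studied by Wiegerinck \cite{Wie} and J\"oricke \cite{Jor}. The answer there is given by the index, unless the index is zero. In that case J\"oricke proved convexity generically, and gave a $\C^2$ example in which it fails. For $n\ge3$, parabolic points occur on generic manifolds and need not be isolated \cite{Web}. Nearby elliptic points are an obvious obstruction, but to our knowledge no general criterion has been available; see the discussions in \cite{Ala,Elg,SS}.

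Our criterion uses the following data. Suppose that $T^c_pM=T_pM\cap iT_pM$ is a complex line. Near $p$, write the restriction of $dz_1\wedge\dots\wedge dz_n$ to $M$ as a function $B=a+ib$ times a nowhere vanishing complex $n$-form. The zeros of $B$ are the complex points, and $p$ is \emph{nondegenerate} if $dB$ does not vanish identically on $T_p^cM$. We then choose the $n$-form so that the same is true of $da$. Let $L=\frac12(L_1+iL_2)$ be a nowhere vanishing complex vector field on $M$ such that every $Lz_j$ is a smooth multiple of $B$. For instance, $L$ can span the common kernel of $n-1$ of the forms $dz_j$ that are independent on $M$. We put
$$\Gamma=\{a=0\}\subset M,\qquad V=(L_1a)L_2-(L_2a)L_1 .$$
Near $p$, the set $\Gamma$ is a totally real hypersurface of $M$, and $V$ is a nowhere vanishing real vector field tangent to $\Gamma$.

\begin{defn}
The manifold $M$ satisfies \emph{condition $(\Psi)$} at $p$ if, in some neighborhood of $p$ in $\Gamma$, there is no integral curve $\sigma$ of $V$ with
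$$b(\sigma(s_1))<0<b(\sigma(s_2)),\qquad s_1<s_2 .$$
\end{defn}

The name comes from the condition of Nirenberg and Treves \cite{NT} for local solvability, which has the same form.

\begin{thm}\label{main}
Let $p$ be a nondegenerate complex point of a smooth real $n$-manifold $M\subset\CC^n$. The following are equivalent:
\begin{enumerate}
\item[(a)] $M$ is locally polynomially convex at $p$,
\item[(b)] on some compact neighborhood of $p$ in $M$, every continuous function is a uniform limit of holomorphic polynomials,
\item[(c)] $M$ satisfies condition $(\Psi)$ at $p$.
\end{enumerate}
\end{thm}

The theorem holds for every choice of $B$ and $L$, so $(\Psi)$ does not depend on these choices.

The failure of $(\Psi)$ can be measured. Let $K_\delta$ be the part of $M$ in the closed ball of radius $\delta$ about $p$. Let $\W(\delta)$ be the supremum of all $W\ge0$ for which there are an integral curve $\sigma$ of $V$ in $\Gamma\cap K_\delta$ and $s_1\le s_0\le s_2$ with
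\begin{equation}\label{well}
\int_{s_1}^{s_0}b(\sigma(s))\,ds\le-W,\qquad \int_{s_0}^{s_2}b(\sigma(s))\,ds\ge W .
\end{equation}
Taking for $s_0$ a minimum point of the primitive of $b\circ\sigma$, we see that $(\Psi)$ holds exactly when $\W(\delta)=0$ for small $\delta$. By a \emph{holomorphic disc with boundary in $K$} we mean a bounded embedded complex curve $\Lambda$, biholomorphic to the unit disc, with $\bar\Lambda\setminus\Lambda\subset K$.

\begin{thm}\label{hull}
Let $p$ be a parabolic point of $M$. There is a constant $C$ such that the following holds for all small $\delta$.
\begin{enumerate}
\item[(a)] For every compact $K\subset K_\delta$, the set $\widehat K\setminus K$ is a disjoint union of holomorphic discs with boundary in $K$. All these discs lie in one Lipschitz graph $Y$ of dimension $n+1$.
\item[(b)] $C^{-1}\W(\delta/C)\le\max\{\dist(q,M):q\in\widehat{K_\delta}\}\le C\,\W(C\delta)$.
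\item[(c)] If $(\Psi)$ fails at $p$, then $\widehat{K_\delta}$ contains a nonempty open subset of $Y$.
\end{enumerate}
\end{thm}

We first enclose the hull in a Levi-flat graph. Near a parabolic point its leaves are thin strips. A barrier argument shows that they follow the integral curves of $V$, and that their width is governed by the primitive of $b$.

\section{Coordinates near a complex point}
We write $\Lv\psi(X)$ for the Levi form of $\psi$ on a $(1,0)$-vector $X$. Three standard facts about hulls will be used, see \cite{Sto}. If $\psi$ is plurisubharmonic near a closed ball containing $K$, then $\max_{\widehat K}\psi=\max_K\psi$. Hulls of sufficiently small sets are preserved by local biholomorphisms. Finally, we have Rossi's \emph{local maximum principle} \cite{Ros}: if $U$ is a ball about $q\in\widehat K$ with $\bar U\cap K=\emptyset$, and $\psi$ is plurisubharmonic near $\bar U$, then $\psi(q)\le\max_{\widehat K\cap\partial U}\psi$. In particular, a strictly plurisubharmonic function has no local maximum on $\widehat K\setminus K$.

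Let $p=0$. We use coordinates $(z,\zeta)\in\CC\times\CC^{n-1}$, with
$$z=x+iy,\qquad \zeta=u+iv=(\zeta',w),\qquad \zeta'=t+iv'\in\CC^{n-2}.$$
After a linear change, $T^c_0M$ is the $z$-axis and $M$ is given by
\begin{equation}\label{graph}
v'=\varphi_1(z,t),\qquad w=\varphi_2(z,t),\qquad \varphi_1,\varphi_2=O(2).
\end{equation}
Up to a nonvanishing factor, $B=(\varphi_2)_{\bar z}+O(2)$. The Bishop invariant is
$$\gamma=\frac{|(\varphi_2)_{\bar z\bar z}(0)|}{2|(\varphi_2)_{z\bar z}(0)|}.$$
The vector $L(0)$ is a multiple of $\partial/\partial\bar z$, and $Vb=|\bar LB|^2-|LB|^2$. Hence $Vb$ is positive at elliptic points, zero at parabolic points and negative at hyperbolic points. So $(\Psi)$ fails at elliptic points and holds at hyperbolic ones.

\begin{lem}\label{normal}
If $\gamma<\infty$, there are local holomorphic coordinates in which $M=\{g=0,\ \rho=0\}$, where
$$g=v-F(z,t),\qquad \rho=\rho_0-\rho_0^2,\qquad \rho_0=\RE w-\varphi(z,t).$$
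Here $F=O(3)$ has values in $\RR^{n-1}$, the function $\varphi=O(2)$ is real with $\varphi(z,0)=|z|^2+2\gamma\RE z^2+O(3)$, and $-\rho$ is strictly plurisubharmonic.
\end{lem}
\begin{proof}
Scale $w$ so that $(\varphi_2)_{z\bar z}(0)=1$, and subtract a multiple of $iw$ from $\zeta'$ so that $(\varphi_1)_{z\bar z}(0)=0$. The quadratic parts of $\varphi_1$ and $\IM\varphi_2$ now have no term $z\bar z$. They are therefore imaginary parts of holomorphic quadratic polynomials in $(z,\zeta')$, evaluated at $\zeta'=t$. We subtract these polynomials from $\zeta'$ and $w$, and rotate $z$. Adding a large multiple of $\sum(\zeta'_j)^2$ to $w$ makes $\varphi$ strictly plurisubharmonic in $(z,\zeta')$ and keeps $F=O(3)$. The term $\rho_0^2$ gives positivity in the direction $w$.
\end{proof}

The matrix $g_\zeta=\frac1{2i}I+O(2)$ is invertible. Let $E=\partial/\partial z+O(2)$ be the $(1,0)$-field with $Ez=1$ and $Eg=0$, and put
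$$\beta=\bar E\rho,\qquad -2\beta=\xi+i\eta .$$
Up to terms linear in $t$ and terms of order two,
\begin{equation}\label{xieta}
\xi=2(1+2\gamma)x,\qquad \eta=2(1-2\gamma)y .
\end{equation}

\begin{lem}\label{LB}
Along $M$ we have $L=(L\bar z)\bar E+BZ_1$ and $\beta=\kappa B$, where $Z_1$ is a smooth complex vector field along $M$ and $\kappa$ is a smooth function with $\kappa(0)\ne0$.
\end{lem}
\begin{proof}
The $(1,0)$-part of $L$ is a multiple of $B$ by definition. Write the $(0,1)$-part as $(L\bar z)\bar E+\sum l_j\,\partial/\partial\bar\zeta_j$. Since $Lg=0$ and $g_{\bar\zeta}$ is invertible, each $l_j$ is a multiple of $B$. Now $L\rho=0$ and $L\bar z\neq0$ give $\beta=\kappa B$. By (\ref{xieta}), $d\beta$ is not zero on $T_0^cM$, so $\kappa(0)\ne0$.
\end{proof}

\section{Construction of a Levi-flat filling}
In this section $\gamma<\infty$, and the coordinates are those of Lemma \ref{normal}. For small $r>0$ we put
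$$\rho_r(z,u)=\min\{\rho,\ r^2-|z|^2-|u|^2\},\qquad S=\{g=0,\ \rho_r=0\},$$
$$Y=\widehat S,\qquad Y^\circ=Y\setminus S .$$
The compact set $S$ agrees with $M$ near $0$. Until $r$ is fixed in Lemma \ref{second}, the positive constants $c,C$ do not depend on $r$.

\subsection{The filling and its leaves}
For $n=2$, fillings of graphs go back to Bedford and Gaveau \cite{BG} and Shcherbina \cite{Shc}. The comparison of two points in the next proof is related to S\l odkowski's work on products of local maximum sets \cite{Slo}.

\begin{prop}\label{filling}
For small $r$, the set $Y$ is a graph $v=\Phi(z,u)$ over $\{\rho_r\ge0\}$, with Lipschitz constant $\epsilon\le Cr$. On $Y$ we have $|g|\le Cr\rho$.
\end{prop}
\begin{proof}
On the ball of radius $3r$ the Levi form of $g$ is $O(r)$. So for every unit vector $e\in\RR^{n-1}$, the function $e\cdot g-Cr\rho_r$ is a maximum of two plurisubharmonic functions. It vanishes on $S$, and hence $|g|\le Cr\rho_r$ on $Y$. Thus $Y$ lies over $\{\rho_r\ge0\}$, and $Y^\circ$ lies over $\{\rho_r>0\}$.

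For points $q,\tilde q\in Y$ put
$$\Theta(q,\tilde q)=|v-\tilde v|^2-\epsilon^2|u-\tilde u|^2-\epsilon^2|z-\tilde z|^2 .$$
The estimate for $g$ shows that, with a suitable $\epsilon=Cr\le\frac12$, we have $\Theta\le0$ whenever one of the two points is in $S$. Suppose that $\Theta$ is positive somewhere. For small $\delta>0$, the function $\Theta_\delta=\Theta+\delta(|q|^2+|\tilde q|^2)$ then attains its maximum at a point of $Y^\circ\times Y^\circ$. Let $A$ be the real Hessian of $-\Theta_\delta$ at this point.

We apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero function on each of the two locally compact factors $Y^\circ$. For every $\delta'>0$ it gives real quadratic forms $Q_1,Q_2$ with
$$Q_1\oplus Q_2\le A+\delta'A^2,$$
each of which is a limit of Hessians of quadratic polynomials that have a local minimum on $Y^\circ$. By the local maximum principle, the Levi form of such a polynomial is not negative definite. So there are unit vectors $X_1,X_2\in\CC^n$ with $Q_j(X_j)+Q_j(iX_j)\ge0$. Choose complex numbers $\lambda_j$ so that $X=(\lambda_1X_1,\lambda_2X_2)$ is a unit vector annihilated by $dz-d\tilde z$. Then $\Lv\Theta(X)\ge0$, and we obtain
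$$0\le A(X)+A(iX)+O(\delta')\le-4\delta+O(\delta').$$
This is impossible for small $\delta'$. Hence $\Theta\le0$, and $Y$ is a Lipschitz graph over a compact set $G\subset\RR^{n+1}$ with $\{\rho_r=0\}\subset G\subset\{\rho_r\ge0\}$.

By Browder's theorem \cite{Bro}, a polynomially convex compact subset of $\CC^n$ has no \v Cech cohomology with complex coefficients in degree $n$. Alexander duality shows that $\RR^{n+1}\setminus G$ is connected. A point where $\rho_r>0$ cannot be joined to infinity without meeting $\{\rho_r=0\}$, so it belongs to $G$.
\end{proof}

\begin{lem}\label{plaque}
Through every point $q_0=(z_0,u_0+iv_0)\in Y^\circ$ passes a holomorphic graph $\zeta=f(z)$, $|z-z_0|<c\rho_r(q_0)$, contained in $Y^\circ$. Its germ at $q_0$ is unique, and $|f'|\le2\epsilon$.
\end{lem}
\begin{proof}
Extend $\Phi$ to $\RR^{n+1}$ with the same Lipschitz constant. Let $T$ be the conjugation operator on $L^2$ of the circle with normalized measure. Bishop's equation
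$$u(\vartheta)=u_0-T\big[\Phi(z_0+se^{i\vartheta},u(\vartheta))\big]$$
has a solution in $L^2$ by the contraction principle. Since $T$ commutes with rotations,
$$\|u(\cdot+\vartheta)-u\|\le\epsilon\big(s|\vartheta|+\|u(\cdot+\vartheta)-u\|\big).$$
So $\|u'\|\le s$, and $u$ is continuous with $|u-u_0|\le2\pi s$. The function $u+i\Phi$ is the boundary value of a holomorphic map $f$ on $|z-z_0|<s$ with $\RE f(z_0)=u_0$. For $s=c\rho_r(q_0)$, the graph of $f$ lies over $\{\rho_r>0\}$ and has its boundary in $Y$. It therefore lies in $Y^\circ$, and it passes through $q_0$.

The Lipschitz bound gives $|\IM\lambda f'|^2\le\epsilon^2(1+|\RE\lambda f'|^2)$ for $\lambda=1,i$, and thus $|f'|\le2\epsilon$. It also gives
\begin{equation}\label{cone}
\RE\sum_j(\zeta_j-f_j(z))^2\ge\tfrac12|\zeta-f(z)|^2,\qquad (z,\zeta)\in Y .
\end{equation}
On a second holomorphic graph in $Y$ through $q_0$, the left side is a nonnegative harmonic function with a zero. It vanishes identically, which proves uniqueness.
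\end{proof}

We call these graphs \emph{plaques}. They join up into connected Riemann surfaces, the \emph{leaves}, on which $z$ is a local coordinate. A path of finite length in the $z$-plane can be lifted to a leaf for as long as $\rho_r$ stays away from zero. By Montel's theorem, the closure of a leaf in $Y^\circ$ is a union of leaves.

\begin{lem}\label{saturated}
Let $K\subset S$ be compact. Then $\widehat K\setminus K$ is the union of all leaves $\Lambda$ with $\bar\Lambda\cap S\subset K$.
\end{lem}
\begin{proof}
At each point of $S$, one of the strictly plurisubharmonic functions $-\rho$ and $|z|^2+|u|^2$ attains its maximum over $Y$. Hence $\widehat K\cap S=K$.

Suppose that $\bar\Lambda\cap S\subset K$. If $P$ is a polynomial and $\delta>0$, then $|P|^2+\delta|z|^2$ is strictly subharmonic on leaves, so its maximum over $\bar\Lambda$ is attained on $S$. Thus $\Lambda\subset\widehat K$.

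It remains to see that $\widehat K$ meets every plaque $\zeta=f(z)$ in an open subset. If not, there is a point $z_1$ outside $\{z:(z,f(z))\in\widehat K\}$ that has a unique nearest point $z_2$ in this set. Consider the plurisubharmonic functions
$$\psi_N=|z-z_1|^{-2}-N\RE\sum_j(\zeta_j-f_j(z))^2$$
on a small closed ball $\bar U$ about $q_2=(z_2,f(z_2))$. By (\ref{cone}) and compactness, $\psi_N<\psi_N(q_2)$ on $\widehat K\cap\partial U$ for large $N$. This contradicts the local maximum principle.
\end{proof}

\subsection{The slope of the leaves}
From now on $D,\bar D,D_x,D_y$ denote the derivatives along the leaves with respect to $z,\bar z,x,y$. We put $\nabla=(D_x,D_y)$ and $\Delta=4D\bar D$. Write the tangent vector $(1,f')$ of a leaf as $E+\omega$, where $\omega$ has only $\zeta$-components. For a smooth function $\psi$ on $\CC^n$,
\begin{equation}\label{chain}
D\psi=E\psi+\psi_\zeta\,\omega,\qquad \Delta\psi=4\Lv\psi(E+\omega).
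\end{equation}
In particular,
\begin{equation}\label{basic}
|\omega|\le C|\nabla g|,\quad |\Delta g|\le Cr,\quad \bar D\rho=\beta+O(|\omega|),\quad |\nabla\beta|\le C .
\end{equation}
We will use the gradient estimate at the center of a disc of radius $R$,
\begin{equation}\label{gradient}
|\nabla\psi|\le C\big(R^{-1}\sup|\psi|+R\sup|\Delta\psi|\big).
\end{equation}
Errors will be measured by the function
$$m=(\rho+|\beta|^2)^{1/2}.$$

\begin{lem}\label{first}
Let $r$ be small. At all points $q\in Y^\circ$ close enough to $0$,
\begin{equation}\label{firstest}
|\omega|\le Crm,\qquad |\nabla\rho+(\xi,\eta)|\le Crm .
\end{equation}
Moreover, the leaf contains a graph, centered at $q$, over a disc of radius $c\rho(q)/m(q)$, on which $\rho\le2\rho(q)$ and $m\le4m(q)$.
\end{lem}
\begin{proof}
Put $\hat m=m+|\omega|$ and $R=c_0\rho/\hat m\le c_0\sqrt\rho$. Consider a graph in the leaf, centered at $q$, over a disc of radius at most $R(q)$, on which $\hat m\le4\hat m(q)$. If $c_0$ is small, (\ref{basic}) shows that on this graph
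\begin{equation}\label{ondisc}
|\rho-\rho(q)|\le\tfrac12\rho(q),\qquad |\beta-\beta(q)|\le\tfrac12\hat m(q),\qquad m\le2\hat m(q).
\end{equation}
Call $q$ \emph{good} if such a graph exists with radius $R(q)$. At a good point, (\ref{gradient}) applied to $g$ gives $|\omega|\le Cr(\rho/R+R)\le Cr\hat m$. For small $r$ this yields $|\omega|\le Crm<m$, and all assertions of the lemma follow at $q$.

Suppose that a point $q$ near $0$ is not good. Take the largest disc over which the leaf is a graph centered at $q$ with $\hat m<4\hat m(q)$. Its radius is less than $R(q)$, and by (\ref{ondisc}) the graph continues past the boundary. So there is a boundary point $q'$ with $\hat m(q')=4\hat m(q)$. By (\ref{ondisc}) we have $|\omega(q')|\ge m(q')$, so $q'$ is not good, and also $R(q')\le\frac38R(q)$.

We repeat the argument. The steps have total length at most $C\sqrt{\rho(q)}$, so all the points stay in the ball of radius $r/2$ if $q$ is close enough to $0$. Along the resulting sequence $\hat m\to\infty$, which is impossible because $\hat m$ is bounded.
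\end{proof}

\subsection{The parabolic case}
Let now $\gamma=\frac12$. All limits and symbols $o(\cdot)$ refer to $q\to0$ in $Y^\circ$. Since $\omega\to0$, formulas (\ref{xieta}) and (\ref{chain}) give
\begin{equation}\label{limits}
\nabla\xi\to(4,0),\qquad\nabla\eta\to0,\qquad\Delta\rho\to-4 .
\end{equation}
This allows us to gain one order in Lemma \ref{first}.

\begin{lem}\label{second}
Fix $r$ small enough. There is a smooth complex vector field $Z$ with $Z(0)=0$ such that, for every smooth function $\psi$,
$$\bar D\psi=\bar E\psi+\beta Z\psi+O(m^2)\qquad\text{on $Y^\circ$ near $0$.}$$
\end{lem}
\begin{proof}
Put $k=\Lv g(E)/\Lv\rho(E)$ and $h=g-k\rho$. Then $k(0)=0$ and
$$\Lv h(E)=-2\RE(\beta\,Ek)-\rho\,\Lv k(E)=O(m).$$
So $|h|\le C\rho$ and $|\Delta h|\le Cm$ on $Y^\circ$ near $0$.

Let $U$ be a small ball about $0$. Let $\chi$ be a smooth function that vanishes near $0$ and is positive on $\partial U$. We define $\mu\ge0$ on $Y\cap\bar U$ by
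$$\mu^2=\rho+\tfrac18\xi^2+(40\eta)^2+\chi^2 .$$
Then $m^2\le2\mu^2$. By (\ref{firstest}) and (\ref{limits}), the leading contributions of $\rho$ and $\frac18\xi^2$ cancel, and
$$\nabla(\mu^2)=(0,-\eta)+O(r\mu)+o(\mu)+2\chi\nabla\chi,\qquad \Delta(\mu^2)=o(1)+\Delta(\chi^2).$$
We choose first $r$, then $U$, and then the $\C^2$ norm of $\chi$ so small that
$$|\nabla\mu|\le\tfrac1{20},\qquad\Delta\mu\le\frac1{2\mu},\qquad|\nabla\rho|\le3\mu,\qquad\Delta\rho\le-3$$
on $Y^\circ\cap U$. Since $\rho\le\mu^2$, it follows that
$$\Delta(\mu\rho)\le-3\mu+\tfrac3{10}\mu+\tfrac12\mu\le-2\mu .$$
For large $N$, the functions $\pm h_j-N\mu\rho$ are therefore strictly subharmonic on the leaves in $U$. They vanish on $S\cap\bar U$ and are nonpositive on $Y\cap\partial U$. Hence they are nonpositive on $Y\cap\bar U$, and $|h|\le Cm\rho$ near $0$.

Applying (\ref{gradient}) on the discs of Lemma \ref{first}, we get $|\nabla h|\le Cm^2$. On the other hand,
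$$Dh=g_\zeta\,\omega-k(\bar\beta+\rho_\zeta\,\omega)+O(\rho).$$
Thus $\omega=\bar\beta\,(g_\zeta-k\rho_\zeta)^{-1}k+O(m^2)$, and the lemma follows from the conjugate of (\ref{chain}).
\end{proof}

We extend functions on $M$ to $\CC^n$ by letting them depend only on $(z,t)$. For $q\in Y$ near $0$, the point of $M$ with the same $(z,t)$ is at distance $O(\rho)$ from $q$, and $\dist(q,M)$ is comparable to $\rho$. Put $\iota=L\bar z$, a nonvanishing function. Lemmas \ref{LB} and \ref{second} give, for smooth functions $\psi$ on $M$,
\begin{equation}\label{onM}
\iota\bar D\psi=L\psi+BZ_2\psi+O(m^2),\qquad \bar D\rho=\kappa_1B+O(m^2).
\end{equation}
Here $Z_2$ is a smooth complex vector field on $M$, and $\kappa_1$ is smooth with $\kappa_1(0)=\kappa(0)$. Also, $m^2$ is comparable to $\rho+|B|^2$.

Multiplying $B$ by a nonzero real constant changes neither $(\Psi)$ nor $\W$. On $T_0^cM$ we have $d\beta=-2\,dx$, so we may assume that $dB=4(1+i\nu)\,dx$ there, with $\nu\in\RR$. Then $\kappa(0)=-1/(2+2i\nu)$, and
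\begin{equation}\label{a}
\nabla a\to(4,0),\qquad a=\xi-\nu\eta+o(m),\qquad \nabla\rho=-(\xi,\eta)+o(m).
\end{equation}
Let $\Sigma=\{a=0\}\cap Y^\circ$. Near $0$ it meets the leaves in smooth curves. The next lemma reduces the study of a leaf to these curves.

\begin{lem}\label{retract}
There are an open neighborhood $U_1$ of $0$ and a map $\Pi:Y^\circ\cap U_1\to\Sigma$, continuous on each leaf, with the following properties.
\begin{enumerate}
\item[(a)] The point $q$ is joined to $\Pi q$ in its leaf by the lift of a segment of length at most $C|a(q)|$, which depends continuously on $q$ in the leaf.
\item[(b)] On this lift $\rho\ge\frac12\rho(q)$, and $\rho(\Pi q)\ge\frac1{20}a(q)^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $z_0,a_0,\eta_0$ be the values at $q$. If $a_0=0$, we put $\Pi q=q$. Otherwise we lift the segment
$$z(s)=z_0-s|a_0|\Big(\sgn a_0+\frac{iN\eta_0}{|a_0|+|\eta_0|}\Big),\qquad s\ge0,$$
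until $a$ vanishes. The constant $N$ depends only on $\nu$, and is so large that
$$\frac{N\eta_0^2}{|a_0|+|\eta_0|}\ge(|\nu|+1)|\eta_0|-\frac{|a_0|}{100}$$
for all $a_0\neq0$ and $\eta_0$. Along the lift, $|a|$ decreases at the rate $(4+o(1))|a_0|$, and $\eta=\eta_0+o(|a_0|)$. By (\ref{a}), we have $m\le C(\sqrt\rho+|a_0|+|\eta_0|)$ and
\begin{align*}
\frac1{|a_0|}\frac{d\rho}{ds}&\ge|a|-|\nu\eta_0|+\frac{N\eta_0^2}{|a_0|+|\eta_0|}-o\big(\sqrt\rho+|a_0|+|\eta_0|\big)\\
&\ge|a|-\frac{|a_0|}{25}-\frac{\rho}{|a_0|}.
\end{align*}
In the last step we used $\sqrt\rho\le|a_0|+\rho/|a_0|$. Therefore
$$\frac d{ds}(e^s\rho)\ge e^sa_0^2\big(\max\{1-5s,0\}-\tfrac1{25}\big).$$
The integral of the right side over $[0,s]$ is nonnegative for $s\le\frac13$, and is at least $0.08\,a_0^2$ for $\frac15\le s\le\frac13$. So $\rho\ge e^{-1/3}\rho(q)$, and the lift exists until $a$ vanishes, which happens at some $s\in[\frac15,\frac13]$. We let $\Pi q$ be the endpoint. This proves (b) and the bound in (a). Continuity follows from transversality where $a_0\ne0$, and from the bound in (a) where $a_0=0$.
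\end{proof}

Choose coordinates $(\tau,\theta)\in\RR\times\RR^{n-2}$ on $\Gamma$, centered at $0$, with $V=\partial/\partial\tau$, and extend them smoothly to $M$. The curves cut out by $\Sigma$ on the leaves are tangent to
$$\widetilde V=|\iota|^2\big((D_xa)D_y-(D_ya)D_x\big)=4\IM\big(\overline{\iota\bar Da}\cdot\iota\bar D\big),$$
while $V=4\IM(\overline{La}\cdot L)$. On $\Sigma$ we have $B=ib$, so (\ref{onM}) gives
$$\widetilde V\tau=1+O(m),\qquad \widetilde V\theta=b\alpha+O(m^2),\qquad \widetilde V\rho=-\lambda b+O(m^2).$$
Here $\alpha$ and $\lambda=-4\RE(\overline{La}\,\iota\kappa_1)$ are smooth on $\Gamma$, and
$$\lambda(0)=-8|\iota(0)|^2\RE\kappa(0)>0 .$$
Put $\ell=\rho/\lambda$. Since $Y$ is a graph, $(\tau,\theta,\ell)$ with $\ell>0$ are continuous coordinates on $\Sigma$ near $0$. With $\tau$ as the parameter, our curves satisfy
\begin{equation}\label{ode}
\ell'=-b+O(\ell+b^2),\qquad\theta'=b\alpha+O(\ell+b^2),
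\end{equation}
where $b=b(\tau,\theta)$.

We call a maximal curve of this kind in the box
$$\{|\tau|<\delta_0,\ |\theta|<\delta_0,\ 0<\ell<\delta_0\}$$
a \emph{spine}. Exactly one spine passes through each point of the box. By Lemma \ref{plaque}, both of its ends tend to the boundary of the box. In particular, if a spine stays in a sufficiently small neighborhood of $0$, then $\ell\to0$ at both ends.

\begin{lem}\label{energy}
If $\delta_0$ is small, the following holds. On any arc of a spine that passes through $(\tau_0,\theta_0,\ell_0)$ and satisfies $\ell\le H$, we have
$$|\theta(\tau)-\theta_0|\le CH,\qquad\Big|\ell(\tau)-\ell_0+\int_{\tau_0}^\tau b(s,\theta_0)\,ds\Big|\le\frac H{10}.$$
\end{lem}
\begin{proof}
Along the arc, $|b|\le C\delta_0$ and the derivatives of $b$ and $\alpha$ are bounded. By (\ref{ode}),
$$b^2=-b\ell'+O\big(\delta_0(\ell+b^2)\big).$$
Integration by parts gives $|\int b\ell'\,d\tau|\le C\delta_0H$ on every subarc. For small $\delta_0$ it follows that
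$$\int(\ell+b^2)\,d\tau\le C\delta_0H .$$
Since $(\theta+\ell\alpha)'=O(\ell+b^2)$, we obtain the first estimate. It shows that $b(\tau,\theta(\tau))=b(\tau,\theta_0)+O(H)$. Integrating the first equation in (\ref{ode}) now gives the second estimate with the bound $C\delta_0H$.
\end{proof}

We fix such a $\delta_0$, and shrink $U_1$ so that $\Pi$ takes values in the box.

\begin{lem}\label{disc}
Let $\sigma$ be a spine contained in a sufficiently small neighborhood of $0$, and let $H=\max_\sigma\ell$. Then the leaf $\Lambda$ containing $\sigma$ is a holomorphic disc with boundary in $M$. It lies within distance $C\sqrt H$ of $\sigma$, and $\rho\le CH$ on $\Lambda$.
\end{lem}
\begin{proof}
We use the topology of the leaf. The set $\Lambda'=\{q\in\Lambda\cap U_1:\Pi q\in\sigma\}$ is open and closed in $\Lambda\cap U_1$. By Lemma \ref{retract}, it lies within distance $C\sqrt H$ of $\sigma$, and $\rho\le CH$ on it. In particular it stays away from $\partial U_1$, so $\Lambda'=\Lambda$.

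The segments of Lemma \ref{retract} deform $\Lambda$ onto the arc $\sigma$. Thus $\Lambda$ is simply connected. It carries the nonconstant bounded holomorphic function $z$, so it is a disc.

Let $s>0$. Every point of $\Lambda\cap\{\rho\ge2s\}$ is joined to the compact set $\sigma\cap\{\rho\ge s\}$ by a path of bounded length in $\Lambda\cap\{\rho\ge s\}$. The plaques along these paths have radii bounded below, so $\Lambda\cap\{\rho\ge2s\}$ is compact. Hence $\Lambda$ is embedded and $\bar\Lambda\setminus\Lambda\subset M$.
\end{proof}

\section{Local polynomial hulls}
We can now prove the two theorems. A change of coordinates distorts small balls and distances by bounded factors, so we may define $K_\delta$ in the coordinates at hand.

\begin{proof}[Proof of Theorem \ref{hull}]
Let $K\subset K_\delta$ be compact. By Lemma \ref{saturated}, $\widehat K\setminus K$ is a union of leaves. Each such leaf $\Lambda$ lies in the closed ball of radius $\delta$, and contains a spine $\sigma$ by Lemma \ref{retract}. Lemma \ref{disc} now gives (a).

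The function $\ell$ tends to $0$ at both ends $\tau_1<\tau_2$ of $\sigma$. Let $(\tau_0,\theta_0,H)$ be a point of $\sigma$ at which $\ell$ is maximal. Lemma \ref{energy} gives
$$\int_{\tau_1}^{\tau_0}b(s,\theta_0)\,ds\le-\tfrac9{10}H,\qquad\int_{\tau_0}^{\tau_2}b(s,\theta_0)\,ds\ge\tfrac9{10}H .$$
Thus $\frac9{10}H\le\W(C\delta)$. Since $\rho\le CH$ on $\Lambda$, this is the upper bound in (b).

Conversely, suppose that (\ref{well}) holds with $W>0$ on a segment $[\tau_1,\tau_2]\times\{\theta_0\}$ in $K_{\delta'}$, where $\delta'$ is small. Then $W\le C\delta'^2$. Let $\tau_0$ be a minimum point of the primitive of $b(\cdot,\theta_0)$ on this segment. The function $P(\tau)=\int_{\tau_0}^\tau b(s,\theta_0)\,ds$ is nonnegative on $[\tau_1,\tau_2]$, and is at least $W$ at both endpoints.

Follow the spine through $(\tau_0,\theta_0,W/2)$ in either direction. As long as $\ell\le W$ and $\tau_1\le\tau\le\tau_2$, Lemma \ref{energy} gives
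$$|\theta-\theta_0|\le CW,\qquad 0<\ell\le\tfrac6{10}W-P(\tau).$$
So $\ell$ never reaches $W$, and $\tau$ never reaches $\tau_1$ or $\tau_2$. The whole spine therefore lies within distance $C\delta'$ of $0$. By Lemma \ref{disc} the same is true of its leaf, which is then contained in $\widehat{K_{C\delta'}}$. This leaf has a point at distance at least $cW$ from $M$, and the lower bound in (b) follows.

The same argument, with $\frac7{10}$ in place of $\frac6{10}$, applies to all initial points in $\Sigma$ close to $q_0=(\tau_0,\theta_0,W/2)$. If $q\in Y$ is close to $q_0$, then so is $\Pi q$. Hence $\widehat{K_{C\delta'}}$ contains a neighborhood of $q_0$ in $Y$, which proves (c).
\end{proof}

Next we treat hyperbolic points. For $\gamma=\infty$ the filling is not available. There we correct a degenerate defining function by a term that is subharmonic in the complex tangent direction. Corrections of this kind are used in \cite{Sla,SS}.

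\begin{prop}\label{hyperbolic}
If $p$ is hyperbolic, then $K_\delta$ is polynomially convex for small $\delta$.
\end{prop}
\begin{proof}
Let first $\frac12<\gamma<\infty$. Fix $r$ small, and then take $\delta$ small. Suppose that $\widehat{K_\delta}\ne K_\delta$. Then $\rho$ attains a positive maximum $H^2$ over $\widehat{K_\delta}$ at a point $q$, and the leaf through $q$ lies in $\widehat{K_\delta}$. So $\nabla\rho(q)=0$, and (\ref{firstest}) gives $|\beta(q)|\le CrH$.

We lift the segment $z(q)+is$, $0\le s\le H$. Along the lift $m\le CH$, and $D_y\eta\le-(2\gamma-1)$ by (\ref{xieta}). Hence $D_y\rho\ge(2\gamma-1)s-CrH$. The lift therefore exists up to $s=H$, and at its end
$$\rho\ge\big(1+\gamma-\tfrac12-Cr\big)H^2>H^2 .$$
This is a contradiction.

Let now $\gamma=\infty$. We use the coordinates (\ref{graph}), with $(\varphi_2)_{\bar z\bar z}(0)=1$, and redefine $E$ and $\beta$. Put
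$$G=\big(v'-\varphi_1,\ \RE(w-\varphi_2),\ \IM(w-\varphi_2)\big).$$
Given $\epsilon>0$, we can rescale $\zeta'$ so that $|G_{z\bar z}(0)|<\epsilon$. Let $E$ be the $(1,0)$-field with $Ez=1$ that annihilates $v'-\varphi_1$ and $w-\varphi_2$, and put $\beta=-E\bar\varphi_2$. Up to terms linear in $t$ and terms of order two, $\beta=-z$. Write a $(1,0)$-vector as $X=\lambda E+X'$ with $X'z=0$. Near $0$,
\begin{align*}
\Lv|G|^2(X)&=2\sum|XG_j|^2+2G\cdot\Lv G(X)\\
&\ge\tfrac14\big(|X'|^2+|\lambda\beta|^2\big)-|G|\big(4\epsilon|\lambda|^2+C_\epsilon|X'|^2\big).
\end{align*}

Suppose that $H^2=\max|G|$ over $\widehat{K_\delta}$ is positive. Choose $\chi\in\C_0^\infty(\CC)$ with $0\le\chi\le1$ and $\chi(s)=|s|^2$ for $|s|\le\frac12$. For small $\delta$, the Levi form of $H^4\chi(\beta/H)$ at points of $\widehat{K_\delta}$ is at least
$$H^2\big(\tfrac12|\lambda|^2-C_\epsilon|X'|^2\big)$$
where $|\beta|\le H/2$, and at least $-H^2(C_0|\lambda|^2+C_\epsilon|X'|^2)$ elsewhere. The constant $C_0\ge1$ depends only on $\chi$. Put $c=1/(32C_0)$, and take $\epsilon<c/8$ at the outset. For small $\delta$, the function
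$$|G|^2+cH^4\chi(\beta/H)$$
is then strictly plurisubharmonic near $\widehat{K_\delta}$. It is at most $cH^4$ on $K_\delta$, and its maximum over $\widehat{K_\delta}$ is at least $H^4$. This contradicts the local maximum principle. So $\widehat{K_\delta}\subset M$, and $\widehat{K_\delta}=K_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (a) holds if and only if $K_\delta$ is polynomially convex for all small $\delta$. At an elliptic point (c) fails, and so does (a), by the small attached discs of Bishop \cite{Bis}. At a hyperbolic point both hold, by Proposition \ref{hyperbolic}. At a parabolic point they are equivalent by Theorem \ref{hull}(b).

It is standard that (b) implies (a). For the converse we use a theorem of O'Farrell, Preskenis and Walsh \cite{OPW}, combined with the Oka--Weil theorem. Let $K$ be polynomially convex and let $K_0\subset K$ be compact, with $K\setminus K_0$ locally contained in totally real submanifolds. If polynomials are dense in $\C(K_0)$, then they are dense in $\C(K)$. We take $K=K_\delta$ and $K_0=\Gamma\cap K_\delta$. All complex points of $K$ lie in $K_0$. Since $\Gamma$ is totally real, polynomials are dense in $\C(K_0)$ for small $\delta$, see \cite{Sto}.
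\end{proof}

\section{Applications to generic manifolds and to surfaces}
On a generic manifold we have $da\wedge db\ne0$ at the nondegenerate complex points. In this case, elliptic points are the only obstruction.

\begin{cor}\label{transverse}
Let $p$ be a nondegenerate complex point at which $da\wedge db\ne0$. Then $M$ is locally polynomially convex at $p$ if and only if $p$ is not in the closure of the set of elliptic points.
\end{cor}
\begin{proof}
Condition $(\Psi)$ is violated in every neighborhood of an elliptic point, which gives one implication. If there are no elliptic points near $p$, then $Vb\le0$ on the hypersurface $\{b=0\}$ of $\Gamma$. Since $b$ is a coordinate on $\Gamma$, it follows that $Vb\le C|b|$ near $p$. By Gronwall's inequality, $b$ cannot pass from zero to positive values along an integral curve of $V$. So $(\Psi)$ holds.
\end{proof}

The index of an isolated complex point of a surface is the winding number of $B$ around it, for the complex orientation of the tangent plane.

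\begin{cor}\label{surface}
A $\C^\infty$ surface in $\CC^2$ is locally polynomially convex at an isolated parabolic complex point if and only if the index of the point is $0$ or $-1$.
\end{cor}
\begin{proof}
Here $\Gamma$ is a single integral curve of $V$, and $(a,\tau)$ are positively oriented coordinates on the surface. The index is $1$ if $b$ changes sign from $-$ to $+$ along $\Gamma$. It is $-1$ if $b$ changes sign from $+$ to $-$, and $0$ if there is no change of sign.
\end{proof}

In particular, an example like the one of index zero in \cite{Jor} cannot be of class $\C^\infty$. That example also shows that some smoothness beyond $\C^2$ is needed in our results.

Condition $(\Psi)$ holds trivially when every point of $\Gamma$ is a complex point. So the real analytic manifolds with a hypersurface of parabolic points, which Ahern and Gong \cite{AG} showed to have an infinite dimensional moduli space, are all locally polynomially convex.

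\begin{rem}
Every function $b(y,t)$ with $b(0)=b_y(0)=0$ occurs at a parabolic point. Indeed, let $M$ be given by
$$v'=O(x^2),\qquad w=x^2+2ix\,b(y,t)+O(x^3),$$
with arbitrary smooth remainders. We can take $B=x(1-b_y)+ib+O(x^2)$. Then $\Gamma=\{x=0\}$, and on $\Gamma$ the field $V$ is a positive multiple of $\partial/\partial y$. Let $n=3$.
\begin{enumerate}
\item For $b=y^2-t$ we get a generic parabolic point. The hull of $K_\delta$ has thickness comparable to $\delta^3$.
\item For $b=y^3$ the manifold has no elliptic points, and yet it is not locally polynomially convex at $0$. So the transversality in Corollary \ref{transverse} cannot be dropped.
\item For $b=-ye^{-1/t^2}$ the manifold is locally polynomially convex at $0$, and for $b=ye^{-1/t^2}$ it is not. Thus no criterion in terms of the Taylor series at the point is possible.
\end{enumerate}
\end{rem}

\end{document}
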